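\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\BW}{\mathcal W}
\newcommand{\BP}{\mathcal P}
\newcommand{\bS}{\mathscr S}
\newcommand{\bY}{\mathscr Y}
\newcommand{\wh}{\widehat}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\carre}{\hfill$\Box$}

\title{The transonic limit for the Nonlinear Schr\"odinger Equation:\\
higher dimensions, degenerate nonlinearities and non-minimizing waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite energy travelling waves of the nonlinear Schr\"odinger equation with nonzero conditions at infinity, for speeds close to the speed of sound. In every dimension $N\ge2$ we determine the nonlinearities for which the action can be arbitrarily small. For these, any sequence of waves with action of the order of the least action, minimizing or not, splits after rescaling into finitely many solitary waves of a generalized Kadomtsev-Petviashvili equation. This includes the modified (KP-I) limit observed numerically by Chiron and Scheid. In all other cases with $N\ge3$, waves of bounded action split, without rescaling, into finite energy sonic waves, and ground states converge to a single one. In particular, the Gross-Pitaevskii equation has finite energy sonic waves in every dimension $N\ge4$. The least action does not tend to zero in dimensions four and five, which answers a question of Chiron and Mari\c s.
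\end{abstract}

\noindent{\bf MSC (2020)} 35C07, 35B40, 35Q55, 35Q53, 35J20.

\section{Introduction}

This paper deals with the equation
\begin{equation}\tag{NLS}
i\p_t\Psi+\Delta\Psi+F(|\Psi|^2)\Psi=0\quad\text{in }\R^N,\ N\ge2,\qquad |\Psi|\to r_0\ \text{ as }|x|\to\infty,
\end{equation}
where $F(r_0^2)=0$ and $F'(r_0^2)<0$. It models superfluids, condensates and dark solitons in optics. By scaling we take both $r_0$ and the speed of sound $\sqrt{-2r_0^2F'(r_0^2)}$ equal to $1$. The profile of a travelling wave $\Psi=U(x_1-ct,x_\perp)$ solves
\begin{equation}\tag{TW$_c$}
-ic\,\p_1U+\Delta U+F(|U|^2)U=0 .
\end{equation}
We set $\Gamma=6-4F''(1)$ and make two assumptions throughout.

\medskip
\noindent{\bf (H1)} $F$ is continuous on $[0,\infty)$ and $C^2$ near $1$, with $F(s)=-\frac12(s-1)+\frac12F''(1)(s-1)^2+O(|s-1|^3)$. If $N=2$ and $\Gamma=0$, then $F$ is $C^5$ near $1$.

\smallskip
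\noindent{\bf (H2)} There are $C_0,\beta_0>0$ such that $F(s)\le-C_0s^{\beta_0}$ for large $s$.

\medskip
\noindent They hold for the Gross-Pitaevskii nonlinearity $F(s)=\frac12(1-s)$ and for the cubic-quintic one.

\medskip
{\bf Notation and function spaces.} We write $x=(x_1,x_\perp)$, $\|\cdot\|_q$ for the norm of $L^q(\R^N)$, $\langle\cdot,\cdot\rangle$ for the real scalar product of $\mathbb C$, and $\mathbf e_1=(1,0,\dots,0)$. Let $\dot H^1=\{h\in L^1_{loc}:\nabla h\in L^2\}$ and $\mathcal E=\{U\in\dot H^1:|U|-1\in L^2\}$. To $U\in\mathcal E$ we attach
$$s=|U|^2,\qquad a=\tfrac12(s-1),\qquad j=\langle iU,\nabla U\rangle .$$
We also set
$$\e=\sqrt{1-c^2},\qquad d=2N-1,\qquad p_*=\frac{2d}{d-2}.$$

{\bf Hamiltonian structure.} With $V(s)=\int_s^1F$, the energy and the momentum are
$$E(U)=\int|\nabla U|^2+V(s)\,dx,\qquad Q(U)=\int(\p_1v-j_1)\,dx .$$
Here $v\in\dot H^1$ is any real function for which the last integrand is in $L^1$ (see \cite{M2,CM1}).

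In what follows, a {\it wave} is a nonconstant solution $U\in\mathcal E$ of (TW$_c$) with $c\in[\frac12,1]$. It is {\it sonic} if $c=1$, and its {\it action} is $S(U)=E(U)+cQ(U)$. By Propositions 2.2 and 4.1 in \cite{M1}, waves are bounded in $C^{1,1/2}(\R^N)$ by a constant depending only on $N$ and $F$. They satisfy $\nabla U\in H^1$, $|U|\to1$ at infinity, and the Pohozaev identities
\begin{equation}\label{poho}
S(U)=\frac2{N-1}\int|\np U|^2\,dx>0,\qquad E(U)=2\int|\p_1U|^2\,dx .
\end{equation}
If $N\ge3$ we fix the constant phase by requiring $U-1\in L^{2^*}$, where $2^*=\frac{2N}{N-2}$.

Let $T_c$ be the infimum of the action over all waves of speed $c$, with $T_c=\infty$ if there is none. A wave achieving $T_c$ is a {\it ground state}. We shall use the following known result.

\begin{theo}[\cite{M2}; \cite{CM}, Proposition 10]\label{thM}
Let $N\ge3$. Ground states exist for all $c\in[\frac12,1)$, and $T_c$ is decreasing on this interval. Moreover, after a modification of $F$ near infinity which changes neither the waves nor their action, $T_c$ is the minimum of $E+cQ$ over the nonconstant $\psi\in\mathcal E$ such that
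$$P_c(\psi):=E(\psi)+cQ(\psi)-\frac2{N-1}\int|\np\psi|^2\,dx=0 .$$
\end{theo}

\subsection{The two transonic regimes}

Jones and Roberts \cite{JR} predicted that, as $c\to1$, travelling waves are described by the Kadomtsev-Petviashvili I equation (KP-I). B\'ethuel, Gravejat and Saut \cite{BGS1} proved this for the energy minimizers of the planar Gross-Pitaevskii equation. The closest work to ours is that of Chiron and Mari\c s. They show in \cite[Theorem 6]{CM} that if $N\in\{2,3\}$ and $\Gamma\ne0$, the waves given by three minimization problems converge after rescaling to ground states of (KP-I). They also prove that $\inf T_c>0$ if $N\ge6$, or if $N\in\{4,5\}$ and $\Gamma=0$. They leave open whether $T_c\to0$ when $N\in\{4,5\}$ and $\Gamma\neq0$, and they identify no limit for $N\ge4$.

Later, planar branches were constructed from the (KP-I) lump in \cite{LWWY,C}, and the planar Euler-Korteweg system was treated in \cite{V}. Chiron and Scheid found numerically a modified (KP-I) limit for degenerate nonlinearities \cite{CS1}, as well as branches of excited states \cite{CS2}. Compactness results for non-minimizing Gross-Pitaevskii waves are proved in \cite{BR,GLQW}, under a Morse index bound and for speeds bounded away from $1$. For that equation, sonic waves do not exist if $N=2$ \cite{Gr}, and it has been conjectured that finite energy waves exist only at subsonic speeds (see the introduction of \cite{M2}).

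The regime is decided by the function
\begin{equation}\label{G}
G(\zeta)=V\Big(\frac1{1-2\zeta}\Big)-\frac{\zeta^2}{1-2\zeta}=\frac\Gamma3\zeta^3+O(\zeta^4).
\end{equation}
We say that we are in the {\it KP case} if $G(\zeta)=\gamma\zeta^p+O(|\zeta|^{p+1})$ for an integer $p$ with $3\le p<p_*$ and some $\gamma\ne0$, where $\gamma<0$ if $p$ is even. Then $G'(\zeta)=p\gamma\zeta^{p-1}+O(|\zeta|^p)$ by (H1), and we set $\sigma=\frac{2p}{p-2}-d>0$. There are four possibilities:
$$(N,p,\sigma)=(3,3,1),\quad(2,3,3),\quad(2,4,1),\quad(2,5,\tfrac13).$$
The first two are those of \cite{CM}. The limit equation is
\begin{equation}\tag{SW$_p$}
\p_1\Big(\BW-\p_1^2\BW+\frac{p\gamma}2\BW^{p-1}\Big)+\Delta_\perp\p_1^{-1}\BW=0 .
\end{equation}
It is posed in the space $\bY$ of those $\BW\in L^2$ for which the norm below, defined by Fourier transform, is finite:
$$\|\BW\|_\bY^2=\int\BW^2+(\p_1\BW)^2+|\np\p_1^{-1}\BW|^2\,dz,\qquad \bS(\BW)=\|\BW\|_\bY^2+\gamma\int\BW^p\,dz .$$
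The set $\p_1C_c^\infty$ is dense in $\bY$. Let $\bS_{\min}$ be the infimum of $\bS$ over the nonzero solutions. Solutions achieving it are the ground states of (SW$_p$).

\begin{theo}[\cite{dBS1,dBS2}]\label{thKP}
In the KP case, {\rm(SW$_p$)} has ground states. They belong to $H^k$ for all $k$ and satisfy $\int(\p_1\BW)^2=\frac N2\bS_{\min}>0$.
\end{theo}

We can now state the main result.

\begin{theo}\label{main}
Let $N\ge2$.

(i) In the KP case, ground states $U_c$ exist for all $c<1$ close to $1$. For any choice of them, as $c\to1$,
$$T_c\sim\bS_{\min}\,\e^\sigma,\qquad E(U_c)\sim-Q(U_c)\sim\sigma\bS_{\min}\,\e^{\sigma-2}.$$
For any $c_n\nearrow1$, Theorem \ref{splitKP} below applies to $(U_{c_n})$, with $m=1$ and with $\BW^1$ a ground state of {\rm(SW$_p$)}.

(ii) Outside the KP case, $\inf_{1/2\le c\le1}T_c>0$.

(iii) Outside the KP case and for $N\ge3$ (that is, if $N\ge4$, or $N=3$ and $\Gamma=0$), sonic ground states exist. Any sequence of ground states $U_{c_n}$ with $c_n\nearrow1$ converges, up to a subsequence and translations, to a sonic ground state $U$:
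$$\|U_{c_n}-U\|_{W^{1,\infty}}+\|\nabla(U_{c_n}-U)\|_2+\big\||U_{c_n}|^2-|U|^2\big\|_2\to0 .$$
If $q_*$ is the minimum of $-Q$ over sonic ground states, then as $c\to1$,
$$T_c=T_1+q_*(1-c)+o(1-c),\qquad Q(U_c)\to-q_*,\qquad E(U_c)\to T_1+q_* .$$
\end{theo}

In particular, for the Gross-Pitaevskii equation the conjecture recalled above fails at the sonic speed in every dimension $N\ge4$. The convergence statements come from two results which need neither minimality nor a Morse index bound.

\begin{theo}\label{splitKP}
In the KP case, let $U_n$ be waves of speeds $c_n<1$, with $c_n\to1$ and $S(U_n)\le\Lambda\e_n^\sigma$. For large $n$ we can write
$$U_n(x)=\big(1+\alpha_nA_n(z)\big)\exp\big(i\alpha_n\e_n^{-1}\varphi_n(z)\big),\qquad z=(\e_nx_1,\e_n^2x_\perp),\quad\alpha_n=\e_n^{2/(p-2)} .$$
Along a subsequence, there are $m\ge1$ nonzero solutions $\BW^1,\dots,\BW^m$ of {\rm(SW$_p$)} and points $z_n^k$, with $|z_n^k-z_n^l|\to\infty$ for $k\ne l$, such that $\Sigma_n=\sum_k\BW^k(\cdot-z_n^k)$ satisfies
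\begin{equation}\label{convKP}
\|\p_1\varphi_n-\Sigma_n\|_\bY+\|A_n-\Sigma_n\|_2+\|\p_1(A_n-\Sigma_n)\|_2\to0 .
\end{equation}
With $\bS_\infty=\sum_k\bS(\BW^k)$, we have
\begin{equation}\label{asKP}
S(U_n)\sim\bS_\infty\e_n^\sigma,\qquad E(U_n)\sim-Q(U_n)\sim\sigma\bS_\infty\e_n^{\sigma-2}.
\end{equation}
If $p=3$, then $A_n-\Sigma_n$ and $\p_1\varphi_n-\Sigma_n$ tend to $0$ in $W^{2,q}$ for all $1<q<\infty$.
\end{theo}

\begin{theo}\label{splitS}
Let $N\ge4$, or $N=3$ and $\Gamma=0$. Let $U_n$ be waves of speeds $c_n\to1$ with $S(U_n)\le\Lambda$. Along a subsequence, there are $m\ge1$ sonic waves $U^1,\dots,U^m$ and points $x_n^k$, with $|x_n^k-x_n^l|\to\infty$ for $k\neq l$, such that $r_n=U_n-1-\sum_k(U^k-1)(\cdot-x_n^k)$ satisfies
$$\|r_n\|_{W^{1,\infty}}+\|\nabla r_n\|_2+\Big\||U_n|^2-1-\sum_k(|U^k|^2-1)(\cdot-x_n^k)\Big\|_2\to0 .$$
The energy, momentum and action of $U_n$ tend to the sums of those of the $U^k$.
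\end{theo}

Theorems \ref{splitKP} and \ref{splitS} hold without (H2) for uniformly bounded sequences, since $F$ can then be changed near infinity. The sequences of \cite[Theorem 6]{CM} correspond to $p=3$ and $m=1$.

Two questions are not settled here. For $N=2$ outside the KP case we prove only (ii), and we do not identify a limit. In the KP case we do not describe waves whose action is much larger than $\e^\sigma$. In particular, we do not decide whether the three-dimensional Gross-Pitaevskii equation has sonic waves.

\subsection{Scheme of the proof}

By \eqref{poho}, the action seems to control only $\np U$. We show that it controls much more, uniformly up to $c=1$. The first step concerns vortices.

\begin{prop}\label{vortex}
There are $\rho_0,C>0$ such that every wave satisfies $\big|\{|U|\le2\rho_0\}\big|\le C\,S(U)^{\frac{N+1}{N-1}}$.
\end{prop}

Fix $\delta_0\in(0,\frac14)$ such that, on the range $|a|\le\delta_0$, $F$ is $C^2$ and $|a+sF(s)|\le\frac12|a|$.

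\begin{prop}\label{control}
There is $S_1>0$ with the following property. Let $\Lambda>0$, with $\Lambda\le S_1$ if $N=2$. For every wave with $S=S(U)\le\Lambda$ there are a set $\Omega$ and $v\in\dot H^1$ such that $U=|U|{\rm e}^{iv}$ and $|a|\le\delta_0$ outside $\Omega$, $\ |\Omega|+\|\nabla v\|_\infty\le C(\Lambda)$, and
\begin{equation}\label{key}
\|\nabla a\|_{H^1}^2+\|D^2v\|_2^2+\|\np v\|_2^2+\|(a,\nabla a,\nabla v)\|_{p_*}^2\le C(\Lambda)\,S .
\end{equation}
If $S\le S_1$, then $\Omega=\emptyset$ and
\begin{equation}\label{rho}
\int\big|\nabla|U|\big|^2dx=\frac N2S .
\end{equation}
Finally, $\|a\|_\infty+\|\nabla U\|_\infty\to0$ as $S\to0$.
\end{prop}

Identity \eqref{rho} is known for waves of modulus close to $1$ \cite{BGS2,CM}. The exponent $p_*$ in \eqref{key} is invariant under the (KP-I) scaling, and comparing it with the order of $G$ at $0$ gives the dichotomy.

\begin{prop}\label{gap}
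Outside the KP case there is $S_0>0$ such that $S(U)\ge S_0$ for every wave.
\end{prop}

\begin{prop}\label{energy}
If $N\ge4$, or $N=3$ and $\Gamma=0$, every wave with $S(U)\le\Lambda$ satisfies $\|\nabla U\|_2+\|a\|_2\le C(\Lambda)$.
\end{prop}

Proposition \ref{gap} is Theorem \ref{main} (ii). In the plane we also have to construct the waves.

\begin{prop}\label{exist}
In the KP case with $N=2$, ground states exist for all $c<1$ close to $1$, and $\limsup_{c\nearrow1}\e^{-\sigma}T_c\le\bS_{\min}$.
\end{prop}

\section{Estimates in terms of the action}

\subsection{The equations and some Fourier multipliers}

Let $U$ be a wave. Taking the scalar product of (TW$_c$) with $iU$ and with $U$ gives
\begin{equation}\label{hydro}
\dv Y=0,\quad\text{where }Y=j-ca\,\mathbf e_1,\qquad\qquad\Delta a=|\nabla U|^2-cj_1-sF(s).
\end{equation}
For any real $v\in\dot H^1$, put
$$R=j-\nabla v,\qquad g=-|\nabla U|^2+cR_1+a+sF(s).$$
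Let $\BP$ be the operator with symbol $\xi\otimes\xi/|\xi|^2$, which is bounded on $L^q$ for $1<q<\infty$. Then \eqref{hydro} reads
\begin{equation}\label{sys}
\nabla v=\BP(ca\,\mathbf e_1-R),\qquad-\Delta a+a=c\,\p_1v+g .
\end{equation}
Eliminating $v$ gives the convolution equation used in \cite{Gr,BGS1,CM}:
\begin{equation}\label{conv}
D(\xi)\,\wh a=|\xi|^2\wh g-c\,\xi_1\,\xi\cdot\wh R,\qquad D(\xi)=|\xi|^4+\e^2\xi_1^2+|\xi_\perp|^2 .
\end{equation}
On an open set where $U=|U|{\rm e}^{iv}\neq0$, we have
\begin{equation}\label{phase}
R=2a\nabla v,\qquad s\Delta v=c\,\p_1a-2\nabla a\cdot\nabla v .
\end{equation}

\begin{lem}[\cite{H}, Theorem 1.11]\label{horm}
Let $1<r\le2\le q<\infty$ and $\frac1r-\frac1q=\frac1b>0$. If $|\{|M|>t\}|\le Kt^{-b}$ for all $t>0$, then the Fourier multiplier $M$ maps $L^r$ into $L^q$, with norm at most $C(K,r,q,N)$.
\end{lem}

Let $\mu(\xi)=\xi_1^2+|\xi_\perp|$, so that $|\{\mu<t\}|=Ct^{d/2}$. Since $\mu\le\frac32\xi_1^2+\frac12|\xi_\perp|^2/\xi_1^2$, Lemma \ref{horm} with $M=\mu^{-1/2}$ gives the anisotropic Sobolev inequality
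\begin{equation}\label{sob}
\|h\|_{p_*}\le C\big(\|\p_1h\|_2+\|\np\p_1^{-1}h\|_2\big).
\end{equation}
The same bound on $\mu$ shows that $\bY\subset H^{1/2}$. Next, $|\xi|^2\le\sqrt D$ and $\mu\le\sqrt{2D}$, so $|\xi|^2/D\le\sqrt2/\mu$. Hence, uniformly in $c\le1$,
\begin{equation}\label{mult}
\frac{\xi_k\xi_l}{D}\ \text{ and }\ \frac1\mu\ \text{ map $L^r$ into $L^q$}\qquad\text{if }\ 1<r\le2\le q<\infty,\quad\frac1r-\frac1q=\frac2d .
\end{equation}

\subsection{Proof of Proposition \ref{vortex}}

For $k\ne l$ we have $\p_kj_l-\p_lj_k=2\langle i\p_kU,\p_lU\rangle$, and one of the two derivatives is transverse. The curl of $a\,\mathbf e_1$ involves only $\np a$. Since $U$ and $\nabla U$ are bounded, $|\operatorname{curl}Y|\le C|\np U|$. As $Y\in L^2$ is divergence free, \eqref{poho} gives $\|\nabla Y\|_2^2\le CS$.

The equation $\dv Y=0$ also gives $|\xi_1||\wh Y_1|\le|\xi_\perp||\wh{j_\perp}|$, and $\|j_\perp\|_2^2\le CS$. Therefore
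$$\|\nu\,\wh Y_1\|_2^2\le CS,\qquad\text{where }\ \nu(\xi)=|\xi|+\frac{|\xi_1|}{|\xi_\perp|}.$$
The set $\{\nu<t\}$ lies in $\{|\xi_\perp|<t,\ |\xi_1|<t^2\}$, which has measure $Ct^{N+1}$. Lemma \ref{horm} yields $\|Y_1\|_q^2\le CS$ for $q=\frac{2(N+1)}{N-1}$.

Finally $Y_1=j_1+\frac c2(1-|U|^2)$, with $|j_1|\le C|U|$ and $c\ge\frac12$. So $Y_1\ge\frac18$ on $\{|U|\le2\rho_0\}$ if $\rho_0$ is small, and Chebyshev's inequality concludes. \carre

\subsection{Proof of Proposition \ref{control}}

Constants may depend on $\Lambda$.

\medskip
\noindent{\bf Step 1. The phase.} Each point of $\{|U|\le\rho_0\}$ is the center of a ball of fixed radius contained in $\{|U|\le2\rho_0\}$. By Proposition \ref{vortex}, the set $\{|U|\le\rho_0\}$ is empty if $S\le S_1$ and $S_1$ is small. In this case $v$ is the phase of $U$, and we set $\Omega_0=\emptyset$.

Suppose $S>S_1$, so that $N\ge3$. The set $\{|U|\le\rho_0\}$ is covered by at most $C$ unit balls. Merging nearby balls, we cover it by at most $C$ balls $B(x_k,r_k)$, with $1\le r_k\le C$, such that the $B(x_k,3r_k)$ are disjoint. As in \cite{BR}, we use that the complement of the closed balls is simply connected, and write $U=|U|{\rm e}^{i\theta}$ there. By \eqref{phase}, $|\nabla\theta|+|\Delta\theta|\le C$.

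Let $\Omega_0=\bigcup B(x_k,2r_k)$. Put $v=\theta$ outside $\Omega_0$, and $v=\theta_k+\chi_k(\theta-\theta_k)$ in $B(x_k,2r_k)$. Here $\theta_k$ is a value of $\theta$ on $\p B(x_k,2r_k)$, and $\chi_k$ is a cut-off equal to $1$ near this sphere and to $0$ near $\overline B(x_k,r_k)$. In both cases $v\in\dot H^1$, $|\nabla v|+|\Delta v|\le C$ and $|\Omega_0|\le CS$.

\medskip
\noindent{\bf Step 2. Bounds for $\nabla a$ and $v$.} From \eqref{poho} we get $NS=2\int|\nabla U|^2+cQ$. Moreover $Q=-\int R_1$ and $\int Y\cdot\nabla v=0$. Thus
$$NS=\int2|\nabla U|^2-cR_1-2Y\cdot\nabla v\ dx .$$
The integrand equals $2|\nabla|U||^2$ outside $\Omega_0$ and is bounded on $\Omega_0$. This proves \eqref{rho} when $\Omega_0=\emptyset$, and $\|\nabla a\|_2^2\le CS$ in all cases. By \eqref{phase}, $\|D^2v\|_2^2=\|\Delta v\|_2^2\le CS$, and by \eqref{poho}, $\|\np v\|_2^2\le CS$. Applying \eqref{sob} to $\p_1v$ and the embedding $H^1\subset L^{p_*}$ to $\np v$, we find $\|\nabla v\|_{p_*}^2\le CS$.

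\medskip
\noindent{\bf Step 3. Small action.} Let $S(U_n)\to0$. By Step 2, every $C^1_{loc}$ limit of translates of $U_n$ is a constant solution. Hence $\|\nabla U_n\|_\infty\to0$. Suppose that $\|a_n\|_\infty>\delta$ along a subsequence, with $0<\delta\le\delta_0$. Since $a_n$ vanishes at infinity, $|a_n|=\delta$ at some point. Centering there, we obtain a constant solution with $|a|=\delta$. This is impossible because $sF(s)\ne0$ for such $a$. So $\|a_n\|_\infty\to0$.

Set $\Omega=\Omega_0\cup\{|a|>\delta_0\}$. After decreasing $S_1$, this set is empty for $S\le S_1$. If $N\ge3$, it has bounded measure since $\|a\|_{2^*}\le C\|\nabla a\|_2$. Consequently $|\Omega|+|\Omega|^{2/p_*}\le CS$.

\medskip
\noindent{\bf Step 4. Bounds for $\Delta a$ and $a$.} Outside $\Omega$,
$$\Delta a=s^{-1}|\nabla a|^2+s|\nabla v|^2-cs\,\p_1v-sF(s).$$
So $\Delta a=H+O(|\nabla a|+\mathbf 1_\Omega)$ on $\R^N$, where $H$ is a uniformly Lipschitz function of $(a,\nabla v)$ vanishing at the origin. By Step 2, $\|\nabla H\|_2^2\le CS$. Multiplying by $\Delta a$ and integrating by parts gives $\|\Delta a\|_2^2\le CS+CS^{1/2}\|\Delta a\|_2$. Thus $\|\nabla a\|_{H^1}^2+\|\nabla a\|_{p_*}^2\le CS$.

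Finally, by the choice of $\delta_0$,
$$|c\,\p_1v+g|\le\tfrac12|a|+C(|\nabla a|+|\nabla v|+\mathbf 1_\Omega).$$
Since $(1-\Delta)^{-1}$ has norm $1$ on $L^{p_*}$, \eqref{sys} gives $\|a\|_{p_*}^2\le CS$. \carre

\subsection{Proof of Proposition \ref{gap}}

The first part of the argument is valid in the KP case as well. Let $S(U)\le S_1$, and set $\zeta=a/s$ and $w=\p_1v-c\zeta$. Then $s=(1-2\zeta)^{-1}$, and completing the square gives
\begin{equation}\label{lagr}
S(U)=\int s^3|\nabla\zeta|^2+s\big(|\np v|^2+w^2+\e^2\zeta^2\big)+G(\zeta)\ dx .
\end{equation}
In these variables, (TW$_c$) is the Euler-Lagrange system
\begin{align}
0&=\p_1(sw)+\dv_\perp(s\np v),\label{E1}\\
csw&=-\dv(s^3\nabla\zeta)+\e^2s\zeta+\tfrac12G'(\zeta)+3s^4|\nabla\zeta|^2+s^2\big(|\np v|^2+w^2+\e^2\zeta^2\big).\label{E2}
\end{align}
Let $X(U)=\int|\nabla\zeta|^2+|\np v|^2+w^2+\e^2\zeta^2$. By \eqref{rho}, $S(U)\le CX(U)$. Testing \eqref{E1} with $v\in\dot H^1$ gives $\int csw\zeta=-\int s(w^2+|\np v|^2)$. Testing \eqref{E2} with $\zeta\in H^1$ then gives
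\begin{equation}\label{nehari}
\big(2+O(\|\zeta\|_\infty)\big)X(U)=-\int\zeta G'(\zeta)\,dx .
\end{equation}

Outside the KP case we have $-\zeta G'(\zeta)\le C|\zeta|^{p_*}$ for small $\zeta$. Indeed, $p_*<3$ if $N\ge4$. If $N=3$, then $\Gamma=0$ and $p_*<4$. If $N=2$, then $p_*=6$, and either $\zeta G'(\zeta)=O(\zeta^6)$ or $\zeta G'(\zeta)\sim4\gamma\zeta^4$ with $\gamma>0$.

If $S$ is small, so is $\|\zeta\|_\infty$, and \eqref{nehari} and \eqref{key} give $S\le C\|\zeta\|_{p_*}^{p_*}\le CS^{p_*/2}$. Since $p_*>2$ and $S>0$, the action is bounded from below. \carre

\section{The KP case}

\subsection{Proof of Theorem \ref{splitKP}}

\noindent{\bf Step 1. Bounds.} As $S(U_n)\to0$, Proposition \ref{control} gives the lifting, and $s_n\to1$, $\nabla v_n\to0$ uniformly. Write
$$\zeta_n(x)=\alpha_nB_n(z),\qquad\BW_n=\p_1\varphi_n,\qquad\omega_n=\e_n^{-1}(\BW_n-c_nB_n).$$
Then $A_n=(1+o(1))B_n$ and $\p_1A_n=(1+o(1))\p_1B_n$, uniformly on $\R^N$. Since $\alpha_n^2\e_n^{2-d}=\e_n^\sigma$,
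$$X_n:=\e_n^{-\sigma}X(U_n)=\int B_n^2+(\p_1B_n)^2+|\np\varphi_n|^2+\e_n^2|\np B_n|^2+\omega_n^2\ dz .$$
After scaling, \eqref{key} gives
$$\|B_n\|_{p_*}^2+\|\p_1\BW_n\|_2^2\le C\e_n^{-\sigma}S(U_n)\le C\min(\Lambda,X_n).$$
Since $\alpha_n^{p-2}=\e_n^2$, \eqref{nehari} becomes
\begin{equation}\label{neh2}
(2+o(1))X_n=-p\gamma\int B_n^p+o(1)\int|B_n|^p .
\end{equation}
As $2<p<p_*$, it follows that $X_n\le\frac12\|B_n\|_2^2+C\|B_n\|_{p_*}^{p_*}$. Thus $X_n\le C\min(\Lambda,X_n)^{p_*/2}$, and so $C^{-1}\le X_n\le C$. In particular $\BW_n$ is bounded in $\bY$, and $\BW_n-B_n\to0$ in $L^2$, hence in $L^p$ by interpolation.

\medskip
\noindent{\bf Step 2. Weak limits.} In the variable $z$, equations \eqref{E1} and \eqref{E2} read
\begin{align*}
0&=\p_1(\e_n^{-1}s_n\omega_n)+\dv_\perp(s_n\np\varphi_n),\\
c_n\e_n^{-1}s_n\omega_n&=-\p_1(s_n^3\p_1B_n)-\e_n^2\dv_\perp(s_n^3\np B_n)+s_nB_n+\Big(\frac{p\gamma}2+o(1)\Big)B_n^{p-1}+\alpha_nh_n,
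\end{align*}
with $\|h_n\|_1\le CX_n$. The space $\bY\subset H^{1/2}\cap L^{p_*}$ embeds compactly in $L^p_{loc}$. We substitute the second equation into the first and pass to the limit. It follows that every weak limit $\BW$ of translates of $\BW_n$ solves (SW$_p$). By density of $\p_1C_c^\infty$,
\begin{equation}\label{nehKP}
2\|\BW\|_\bY^2=-p\gamma\int\BW^p .
\end{equation}
Since $\bY\subset L^p$, the norms of the nonzero limits are bounded from below.

\medskip
\noindent{\bf Step 3. Splitting.} We argue by concentration-compactness \cite{L}. If $(r_n)$ is bounded in $\bY$ and all sequences of its translates tend weakly to $0$, then $r_n\to0$ in $L^p$. Indeed, its part with frequencies $|\xi|\le L$ tends to $0$ uniformly, and the rest is $O(L^{-1/2})$ in $L^2$. So $r_n\to0$ in measure, and it is bounded in $L^2\cap L^{p_*}$.

As long as $\BW_n-\sum_k\BW^k(\cdot-z_n^k)$ does not tend to $0$ in $L^p$, we can therefore extract a new nonzero weak limit of translates of $\BW_n$, whose centers move away from the previous ones. Since $\sum_k\|\BW^k\|_\bY^2\le\sup_n\|\BW_n\|_\bY^2$, the process stops after $m$ steps, and $B_n-\Sigma_n\to0$ in $L^p$. By \eqref{neh2} and \eqref{nehKP},
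$$X_n\to X_\infty:=\sum_k\|\BW^k\|_\bY^2 .$$
In particular $m\ge1$.

We have $\|\Sigma_n\|_\bY^2\to X_\infty$. By weak convergence, the $L^2$ scalar product of $(B_n,\p_1B_n,\np\varphi_n)$ with $(\Sigma_n,\p_1\Sigma_n,\np\p_1^{-1}\Sigma_n)$ also tends to $X_\infty$. Expanding the squares, we get
\begin{equation}\label{strong}
\|B_n-\Sigma_n\|_2^2+\|\p_1(B_n-\Sigma_n)\|_2^2+\|\np\p_1^{-1}(\BW_n-\Sigma_n)\|_2^2+\e_n^2\|\np B_n\|_2^2+\|\omega_n\|_2^2\to0 .
\end{equation}
By \eqref{phase}, $\|\p_1^2v_n\|_2\le\|\Delta v_n\|_2\le(1+o(1))\|\nabla\zeta_n\|_2$. Hence $\limsup\|\p_1\BW_n\|_2^2\le\sum_k\|\p_1\BW^k\|_2^2$, and the same expansion shows that $\p_1(\BW_n-\Sigma_n)\to0$ in $L^2$. This proves \eqref{convKP}.

\medskip
\noindent{\bf Step 4. Energy and momentum.} By \eqref{lagr} and \eqref{strong}, $\e_n^{-\sigma}S(U_n)\to\bS_\infty$. Passing to the limit in \eqref{rho} and \eqref{poho} gives
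$$\sum_k\|\p_1\BW^k\|_2^2=\frac N2\bS_\infty,\qquad\sum_k\|\np\p_1^{-1}\BW^k\|_2^2=\frac{N-1}2\bS_\infty .$$
By \eqref{nehKP}, $X_\infty=\frac p{p-2}\bS_\infty$. Subtracting, we find $2\sum_k\|\BW^k\|_2^2=\sigma\bS_\infty$. Since $-Q(U_n)=2\e_n^{\sigma-2}\int s_nB_n\BW_n$ and $E=S-cQ$, \eqref{asKP} follows.

\medskip
\noindent{\bf Step 5. Higher regularity for $p=3$.} We use multiplier estimates of the kind introduced in \cite{BGS1}. All norms are taken in the variable $z$, and we drop the index $n$. Let
$$\mathcal A=\e^{-2}(a,\nabla_xa),\qquad\mathcal V=\e^{-2}\nabla_xv,\qquad\mathcal G=\e^{-4}(g,R).$$
By Step 1 and \eqref{key}, $\mathcal A$ is bounded in $L^2\cap L^{p_*}$. The pair $(g,R)$ is a $C^2$ function of $(a,\nabla_xa,\nabla_xv)$ which vanishes at the origin together with its differential.

Put $\xi^\e=(\xi_1,\e\xi_\perp)$ and $D_\e=|\xi^\e|^4+|\xi|^2$. By \eqref{conv}, $\mathcal A$ and $\nabla_z\mathcal A$ are obtained from $\mathcal G$ by finite sums of multipliers $M$ of the form (monomial)$/D_\e$, with
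$$|M|\le|\xi^\e|^2(1+\e|\xi^\e|)(1+|\xi|)/D_\e\le C .$$
Here we used $\e|\xi|\le|\xi^\e|\le|\xi|$. As $D_\e$ is a polynomial in $\xi_1^2,\dots,\xi_N^2$ with nonnegative coefficients, $|\xi^\beta\p^\beta M|\le C_\beta|M|$. The Marcinkiewicz multiplier theorem gives, uniformly in $\e$,
\begin{equation}\label{marc}
\|\mathcal A\|_{W^{k+1,q}}\le C_q\|\mathcal G\|_{W^{k,q}},\qquad1<q<\infty,\quad k=0,1,2.
\end{equation}
By \eqref{sys} and $|R|\le C|a|$, we have $\|\mathcal V\|_q\le C_q\|\mathcal A\|_q$. Hence $\|\mathcal A\|_{W^{1,q}}\le C_q\|\mathcal A\|_{2q}^2$. Since $p_*>N$, finitely many uses of the Sobolev embedding show that $\mathcal A$ is bounded in $W^{1,q}$ for all $1<q<\infty$.

Suppose that $\mathcal A$ is bounded in all $W^{k,q}$, where $1\le k\le3$. Multiplication by $a$ then has norm $O(\e^2)$ on $L^2$ and on $W^{k,q}$. Solving $\mathcal V=\BP(c\e^{-2}a\,\mathbf e_1-2a\mathcal V)$ by a Neumann series (with $\BP$ acting in $x$), we see that $\mathcal V$ is bounded in all $W^{k,q}$. If $k\le2$, so is $\mathcal G$, and \eqref{marc} gains one derivative. Thus $A_n$ and $\BW_n$ are bounded in all $W^{3,q}$, and so is $\Sigma_n$. Interpolation with \eqref{convKP} completes the proof. \carre

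\subsection{Proof of Proposition \ref{exist}}

We adapt the planar minimization scheme of Brezis and Lieb \cite{BL} to a truncated problem for the modulus $1+u$ and the phase $v$. For small $\delta>0$, choose $\tau,\tilde V\in C^2(\R)$ such that
$$\tau(u)=(1+u)^2\quad\text{and}\quad\tilde V(u)=V((1+u)^2)\qquad\text{for }|u|\le\delta .$$
We also require that $1\le\tilde V''\le3$, that $\tau'$ has compact support, and that $\|\tau-1\|_\infty\|\BP\|_{L^q\to L^q}\le\frac12$ for $q=2,4$. For $(u,v)\in H^1\times\dot H^1$, let
$$K(u,v)=\int\tau(u)|\nabla v|^2-c(\tau(u)-1)\p_1v+\tilde V(u)\,dx,\qquad I_c=\inf\{\|\nabla u\|_2^2:u\ne0,\ K(u,v)\le0\}.$$
The scaling $(u(x/\ell),\ell v(x/\ell))$ preserves $\|\nabla u\|_2$ and multiplies $K$ by $\ell^2$.

\medskip
\noindent{\bf Step 1. Upper bound.} Let $\BW$ be a ground state of (SW$_p$) and let $\lambda>1$. With $\alpha=\e^{2/(p-2)}$, take
$$\zeta=c^{-1}\alpha\,\BW(\e x_1,\e^2x_2/\lambda),\qquad u=(1-2\zeta)^{-1/2}-1,\qquad v=c\,\p_1^{-1}\zeta .$$
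By Theorem \ref{thKP}, $\int\BW^2+(\p_2\p_1^{-1}\BW)^2+\gamma\BW^p=0$. The computation leading to \eqref{lagr}, with $w=0$, gives
$$\e^{-\sigma}K(u,v)\to(\lambda^{-1}-\lambda)\|\p_2\p_1^{-1}\BW\|_2^2<0,\qquad\e^{-\sigma}\|\nabla u\|_2^2\to\lambda\bS_{\min}.$$
Hence $\limsup\e^{-\sigma}I_c\le\bS_{\min}$.

\medskip
\noindent{\bf Step 2. $I_c$ is achieved.} Take a minimizing sequence with $\|u_n\|_2=1$. The constraint bounds $\|\nabla v_n\|_2$. The integrand $k(u,v)$ of $K$ satisfies
$$k(u,v)\ge\tilde V(u)-\frac{c^2(\tau(u)-1)^2}{4\tau(u)}\ge\e^2u^2-C|u|^3,$$
so $\|u_n\|_3^3\ge\e^2/C$. By Lions' lemma \cite{L}, after translation and extraction, $u_n\rightharpoonup u\ne0$ in $H^1$ and $\nabla v_n\rightharpoonup\nabla v$ in $L^2$.

Suppose that $K(u,v)>0$, and let $\eta>0$. By the pigeonhole principle there are arbitrarily large $L$ such that, along a subsequence,
$$\int_{L<|x|<2L}u_n^2+|\nabla u_n|^2+|\nabla v_n|^2\le\eta .$$
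Let $\bar v_n$ be the mean of $v_n$ on this annulus. Let $\chi$ vanish on $B_L$ and equal $1$ outside $B_{2L}$, with $|\nabla\chi|\le2/L$. Put $\tilde u_n=\chi u_n$ and $\tilde v_n=\chi(v_n-\bar v_n)$. The Poincar\'e inequality on the annulus and weak lower semicontinuity on $B_L$ give
$$\limsup K(\tilde u_n,\tilde v_n)\le-\int_{B_L}k(u,v)+C\eta,\qquad\limsup\|\nabla\tilde u_n\|_2^2\le I_c-\int_{B_L}|\nabla u|^2+C\eta .$$
For $\eta$ small and $L,n$ large, $K(\tilde u_n,\tilde v_n)<0$, which forces $\tilde u_n\ne0$, and $\|\nabla\tilde u_n\|_2^2<I_c$. This is a contradiction. So $K(u,v)\le0$ and $(u,v)$ is a minimizer. In fact $K(u,v)=0$, for otherwise we could replace $u$ by $tu$ with $t<1$.

\medskip
\noindent{\bf Step 3. The Euler-Lagrange system.} Let $b(u,v)=\int\tau(u)(\p_2v)^2$. At the minimizer $b>0$, since otherwise $\nabla v=0$ and $K>0$. Let $(u',v')$ be a small perturbation of $(u,v)$ in a $C_c^\infty$ direction. Dilating it in $x_2$ by $\lambda$ turns $K$ into $\lambda(K-b)+b/\lambda$, which vanishes for $\lambda=(1-K/b)^{-1/2}$. With this choice,
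$$\lambda\|\p_1u'\|_2^2+\lambda^{-1}\|\p_2u'\|_2^2\ge I_c,$$
with equality at $(u,v)$. Differentiating, we see that $(u,v)$ is a critical point of $\|\nabla u\|_2^2+\beta K$, where
$$2\beta b=\|\p_1u\|_2^2-\|\p_2u\|_2^2 .$$
Dilations of $(u,v)$ with $\lambda>1$ are admissible, so $\beta\ge0$. Also $\beta\ne0$, because $u$ is not harmonic. Scaling with $\ell^2=\beta$, we may assume $\beta=1$. Setting $t=I_c^{1/2}$, we then have $\|\p_2v\|_2\le t=\|\nabla u\|_2$ and
\begin{equation}\label{EL}
2\Delta u=H:=\tau'(u)(|\nabla v|^2-c\,\p_1v)+\tilde V'(u),\qquad\nabla v=\BP\big[(\tau(u)-1)(\tfrac c2\mathbf e_1-\nabla v)\big].
\end{equation}

\noindent{\bf Step 4. Removing the truncation.} Constants are now independent of $c$. The second equation in \eqref{EL} is a fixed point problem for a contraction, both in $L^2$ and in $L^2\cap L^4$. So $\nabla v\in L^4$, and then $u\in H^2$ and
$$\tau(u)\Delta v=\tau'(u)\nabla u\cdot(\tfrac c2\mathbf e_1-\nabla v)\in L^2 .$$
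Thus $y=\|D^2u\|_2+\|D^2v\|_2$ is finite. Let $Z=\|(1+|\nabla v|)\nabla u\|_2$. We have $\|D^2v\|_2\le CZ$ and
$$2\|\Delta u\|_2^2=-\int\nabla H\cdot\nabla u\le CZ^2+CZ\|D^2v\|_2 ,$$
so $y\le CZ$.

Optimizing \eqref{sob} over dilations in $x_2$ gives $\|\p_1v\|_6\le Cy^{2/3}t^{1/3}$. The Gagliardo-Nirenberg inequality gives the same bound for $\|\p_2v\|_6$, as well as $\|\nabla u\|_3\le Ct^{2/3}y^{1/3}$. Therefore $y\le CZ\le Ct+Cty$. By Step 1, $t\to0$ as $c\to1$. So $y+\|\nabla v\|_6\le Ct$ for $c$ close to $1$.

By \eqref{EL}, $|u|\le|\tilde V'(u)|\le C(|\Delta u|+|\nabla v|+|\nabla v|^2)$. Hence the $H^2$ norm of $u$ on any unit ball is at most $Ct$, and $\|u\|_\infty\le Ct<\delta$. It follows that $U=(1+u){\rm e}^{iv}$ is a wave, with $S(U)=\|\nabla u\|_2^2+K(u,v)=I_c$.

Conversely, let $U'$ be a wave of speed $c$ with $S(U')\le I_c$. By Proposition \ref{control}, $U'=(1+u'){\rm e}^{iv'}$ with $\|u'\|_\infty<\delta$ and $S(U')=\|\nabla u'\|_2^2$. Thus $u'\ne0$ and $K(u',v')=0$, so $S(U')\ge I_c$. We conclude that $T_c=I_c$ and that $U$ is a ground state. \carre

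\subsection{Proof of Theorem \ref{main} (i)}

Ground states exist for $c$ close to $1$, and $\limsup\e^{-\sigma}T_c\le\bS_{\min}$. For $N=2$ this is Proposition \ref{exist}. For $N=3$ it follows from Theorem \ref{thM} and the bound $T_c\le\bS_{\min}\e+O(\e^3)$ of \cite[Proposition 9 (ii)]{CM}.

Theorem \ref{splitKP} therefore applies to any sequence of ground states with $c_n\nearrow1$, and $m\bS_{\min}\le\bS_\infty\le\bS_{\min}$. So $m=1$ and $\BW^1$ is a ground state. The limits in \eqref{asKP} do not depend on the subsequence, hence they hold as $c\to1$. \carre

\section{The sonic limit}

In this section $N\ge4$, or $N=3$ and $\Gamma=0$.

\subsection{Proof of Proposition \ref{energy}}

Take $v$ and $\Omega$ from Proposition \ref{control}; ``bounded'' means bounded in terms of $\Lambda$. The function $f=|a|+|\nabla a|+|\nabla v|+\mathbf 1_\Omega$ is bounded in $L^{p_*}\cap L^\infty$, and $|g|+|R|\le Cf^2$. It suffices to bound $f$ in $L^2$. Since $|R|\le C(|a|+\mathbf 1_\Omega)$, \eqref{sys} and \eqref{key} give
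\begin{equation}\label{fa}
\|f\|_q\le C(1+\|a\|_q)\qquad\text{for }2\le q\le p_* .
\end{equation}

{\it The case $N\ge4$.} Suppose that $f$ is bounded in $L^q$, with $2<q\le p_*$. Then $g$ and $R$ are bounded in $L^r$ for $\frac1r=\min(\frac2q,\frac12+\frac2d)$, and $1<r<2$. By \eqref{conv}, \eqref{mult} and \eqref{fa}, $f$ is bounded in $L^{\tilde q}$, where
$$\frac1{\tilde q}=\min\Big(\frac2q-\frac2d,\frac12\Big)\ge\min\Big(\frac1q+\frac12-\frac3d,\frac12\Big).$$
As $d\ge7$, we reach the exponent $2$ in finitely many steps.

\medskip
{\it The case $N=3$, $\Gamma=0$.} Here $d=5$ and $p_*=\frac{10}3$, and we need a cancellation. By (H1), $a+sF(s)=(1-\frac\Gamma2)a^2+O(|a|^3)$. Hence $\tilde g=g-cR_1+\e^2(\p_1v)^2$ satisfies
$$\tilde g=(a-c\,\p_1v)(a+c\,\p_1v)+O(|\nabla a|^2+|\np v|^2+f^3).$$
By \eqref{sys}, $a-c\,\p_1v=\Delta a+g$. Therefore $|\tilde g|+|R_\perp|\le Cfh$, where $h=|\Delta a|+|\nabla a|+|\np v|+f^2$ is bounded in $L^2$. We rewrite \eqref{conv} as
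$$\wh a=\frac{|\xi|^2\wh{\tilde g}-c\,\xi_1\xi_\perp\cdot\wh{R_\perp}}D+\frac{c|\xi_\perp|^2\wh{R_1}-\e^2|\xi|^2\wh{(\p_1v)^2}}D .$$
The second term is bounded in $L^2$, because $|\xi_\perp|^2\le D$, $\e^2|\xi|^2\le D$, and $f^2$ is bounded in $L^2$.

The product $fh$ is bounded in $L^{5/4}$, so by \eqref{mult} $a$ is bounded in $L^{5/2}+L^2$. Since $a$ is also bounded in $L^\infty$, it is bounded in $L^{5/2}$, and so is $f$ by \eqref{fa}. Then $fh$ is bounded in $L^{10/9}$. A second use of \eqref{mult} and \eqref{fa} bounds $f$ in $L^2$. \carre

\subsection{Proof of Theorem \ref{splitS}}

By Proposition \ref{energy}, $\|\nabla U_n\|_2$, $\|a_n\|_2$ and $\|U_n-1\|_{2^*}$ are bounded. Any sequence of translates of $U_n$ has a subsequence converging in $C^1_{loc}$. By Fatou's lemma and Proposition \ref{gap}, the limit is either the constant $1$ or a sonic wave $U$ with $S(U)\ge S_0$. In the latter case $(U,\nabla U)\to(1,0)$ at infinity, by uniform continuity.

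We extract the $U^k$ one at a time. If the current remainder $r_n$ does not tend to $0$ uniformly, we center at points where $|r_n|$ is bounded from below. These points move away from the previous centers and produce a new sonic wave. By \eqref{poho} and Fatou's lemma, $\sum_kS(U^k)\le\Lambda$. So the process stops after $m\le\Lambda/S_0$ steps. Then $r_n\to0$ in $L^\infty$, and in $W^{1,\infty}$ by the $C^{1,1/2}$ bound.

For a continuous function $h=h(c,U,\nabla U)$ with $h(c,1,0)=0$, put
$$[h]_n=h(c_n,U_n,\nabla U_n)-\sum_kh(1,U^k,\nabla U^k)(\cdot-x_n^k).$$
Then $[h]_n\to0$ uniformly, as one sees by treating separately the points close to a center and those far from all centers.

We now use \eqref{sys} and \eqref{conv} with $v=\Theta(U)$, where $\Theta:\mathbb C\to\R$ is smooth and equals the argument near $1$. Then $a$, $\nabla v$, $g$ and $R$ are functions of the above type. We have $|g|+|R|\le C(a^2+|\nabla U|^2+|U-1|^{2^*})$. So $[g]_n$ and $[R]_n$ are bounded in $L^1$, and they tend to $0$ in $L^r$ for all $r>1$.

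Write \eqref{conv} as $\wh a=M_c\wh\Phi$, with $\Phi=(g,R)$, and let $\Phi^k$ correspond to $U^k$. By \eqref{mult} with $\frac1r=\frac12+\frac2d$,
$$\|[a]_n\|_2\le C\|[\Phi]_n\|_r+C\sum_k\big\|(M_{c_n}-M_1)\wh{\Phi^k}\big\|_2 .$$
The last sum tends to $0$ by dominated convergence, since $|M_c|\le C/\mu$ and $\wh{\Phi^k}/\mu\in L^2$. Thus $[a]_n\to0$ in $L^2$. Then $[\nabla v]_n\to0$ in $L^2$ by \eqref{sys}. Also $[\nabla a]_n\to0$ in $L^2$, because $\Delta[a]_n$ is bounded in $L^2$.

Finally, $h=\nabla U-\nabla a-i\nabla v$ satisfies $|h|\le C|U-1||\nabla U|$. So $[h]_n$ is bounded in $L^{N/(N-1)}$ and tends to $0$ in $L^2$. Hence $\nabla r_n=[\nabla U]_n\to0$ in $L^2$. By \eqref{poho} the action and the energy split, and so does $Q=(S-E)/c$. Since $S(U_n)\ge S_0$, we have $m\ge1$. \carre

\subsection{Proof of Theorem \ref{main} (iii)}

We compare different speeds by a dilation, as in \cite[Proposition 10]{CM}. Let $U$ be a wave of speed $c_0$, action $S\le\Lambda$ and momentum $Q$. Let $U_\ell(x)=U(x_1/\ell,x_\perp)$. By \eqref{poho},
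$$2\ell P_c(U_\ell)=S(1-\ell^2)-c_0Q(1-\ell)^2+2\ell(c-c_0)Q .$$
Propositions \ref{gap} and \ref{energy} give $S\ge S_0$ and $|Q|\le C(\Lambda)$. For small $|c-c_0|$, the right-hand side thus has a root $\ell=1+(c-c_0)Q/S+O((c-c_0)^2)$. For this root, $E(U_\ell)+cQ(U_\ell)=\ell S$. If $c<1$, Theorem \ref{thM} yields
\begin{equation}\label{comp}
T_c\le S(U)+(c-c_0)Q(U)+C(\Lambda)(c-c_0)^2 .
\end{equation}

Let $T_*=\lim_{c\nearrow1}T_c$, which is finite by monotonicity. Taking $c_0=1$ in \eqref{comp} shows that $T_*\le T_1$. Theorem \ref{splitS}, applied to ground states with $c_n\nearrow1$, gives $T_*=\sum_kS(U^k)\ge mT_1$. Since $T_1>0$, we get $m=1$ and $S(U^1)=T_1=T_*$. This proves the existence of sonic ground states and the convergence.

Define $q_*$ as the infimum of $-Q$ over sonic ground states. We apply \eqref{comp} to these waves. We also apply it to $U_c$, letting the new speed tend to $1$. This gives
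$$-Q(U_c)-C(1-c)\le\frac{T_c-T_1}{1-c}\le q_*+C(1-c).$$
Every limit point of $-Q(U_c)$ as $c\to1$ is the value of $-Q$ at a sonic ground state, so it is at least $q_*$. Hence $q_*$ is achieved, and both $-Q(U_c)$ and $(T_c-T_1)/(1-c)$ tend to $q_*$. Finally, $E(U_c)=T_c-cQ(U_c)\to T_1+q_*$. \carre

\end{document}
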